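# Convergence of generalized complex Monge–Ampère flows without a cone condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** W. Sun proved that the generalized complex Monge–Ampère flow converges under a cone condition and a sign condition on the data. We remove both conditions on every compact Hermitian surface and, for constant coefficients, on every compact Kähler manifold. From any initial metric the flow converges to a unique singular solution, smoothly outside a proper analytic subset. On an arbitrary Hermitian manifold the same conclusion holds as soon as the cone condition is satisfied by a positive current. On Hermitian surfaces, smooth convergence is characterized by an inequality on negative curves.

## 1. Introduction

### 1.1 Setting

Let $M$ be a compact connected complex manifold of dimension $n\ge2$ with Hermitian metrics $\omega,\chi$. Write $dd^c=i\partial\bar\partial$, $\chi_u=\chi+dd^cu$ and $\mathcal H=\{u\in C^\infty(M):\chi_u>0\}$. Integrals and means of functions are taken against $\omega^n$.

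Fix a smooth function $\psi>0$ and constants $b_1,\dots,b_n\ge0$. We assume $b_k>0$ for some $k\le n-1$. The remaining case is the Monge–Ampère equation, whose flow was treated by Cao and Gill.

For a positive $(1,1)$-form $X$ with $\omega$-eigenvalues $\lambda_1\ge\dots\ge\lambda_n$, put
$$F(X)=\psi\,\frac{\sum_k b_kX^{n-k}\wedge\omega^k}{X^n}=\psi\sum_k c_k\,e_k(\lambda_1^{-1},\dots,\lambda_n^{-1}),\qquad G=-\log F .$$
Here $e_k$ is the $k$-th elementary symmetric function and $c_k=b_k/\binom nk$. Let $F_i$ be obtained from $F$ by replacing $\lambda_i^{-1}$ with $0$, and let $P=\max_iF_i=F_1$. The generalized Monge–Ampère equation is $F(\chi_u)=\text{const}$. The *cone condition* at level $a$ is $P(\chi_v)<a$.

We study the flows
$$\dot u=\Phi\big(G(\chi_u)\big),\qquad u(0)=u_0\in\mathcal H,\tag{1.1}$$
where $\Phi\in C^\infty(\mathbb R)$ and $\Phi'>0\ge\Phi''$. The choice $\Phi(y)=y$ gives Sun's flow. The choice $\Phi(y)=\text{const}-e^{-y}$ gives the generalized $J$-flow. Let $m(t)$ be the mean of $u(t)$, and put $\tilde u=u-m$. Set
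$$\mu=\sup_{v\in\mathcal H}\min_MF(\chi_v),\qquad b=-\log\mu .$$
Up to normalization, $\mu$ is the sup-slope of Guo–Song [GS].

For a $\chi$-plurisubharmonic function $v\in\mathrm{PSH}(\chi)$, let $X_v$ be the absolutely continuous part of the current $\chi_v$. We set $F=P=+\infty$ on degenerate semipositive forms.

### 1.2 Known results

Sun [Su] proved smooth convergence of $\tilde u$ for $\Phi(y)=y$ and $u_0=0$. He assumed that $P(\chi_v)<1$ for some $C^2$ function $v$ with $\chi_v>0$. He also assumed either that $F(\chi)\ge1$, or that $\chi,\omega$ are Kähler and $\psi$ is at least the cohomological constant.

On Hermitian manifolds, Phong–Tô [PT] extended this to general operators. Guo–Song [GS], building on Székelyhidi [Sz], characterized smooth solvability by a subsolution at the sup-slope. These results require a smooth subsolution.

For Kähler metrics and constant $\psi$, a smooth subsolution exists exactly when a numerical stability condition holds. This is due to G. Chen [Ch], Datar–Pingali, Song and Fang–Ma [FM1]. Beyond the stable case, the best results I know are the following.

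* In the *semistable* case, Murakami [Mu] proved that the generalized $J$-flow converges in the sense of currents. For further work on that case see [FM2] and [FLZZ].
* For the *$J$-equation* ($b_2=\dots=b_n=0$), Liu [Li] proved a conjecture of Datar–Mete–Song [DMS]. He also showed, with no stability assumption, that the $J$-flow converges smoothly outside a proper analytic subset.

### 1.3 New results

Consider the following condition:
$$dd^c(\chi^j)=0\ \ (1\le j\le n-2),\qquad dd^c(\psi\,\omega^k\wedge\chi^j)=0\ \ (b_k>0,\ j\ge0,\ j+k\le n-2).\tag{H}$$
It involves no positivity or stability. It holds in each of these cases:

* $n=2$, with **arbitrary** $\chi,\omega,\psi$;
* $\chi,\omega$ are Kähler and $\psi$ is constant, with **arbitrary** $n$ and $b_k$;
* $n=3$, and $\chi$ and $\psi\omega$ are pluriclosed;
* $\chi$ is Kähler and $b_1=\dots=b_{n-2}=0$, with arbitrary $\omega,\psi$.

**Theorem 1.** *Assume (H). There is a unique $U\in\mathrm{PSH}(\chi)$ of mean zero with $F(X_U)\le\mu$ almost everywhere. There is also a proper analytic subset $Z\subset M$ with the following properties.*

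1. *On $M\setminus Z$ the function $U$ is smooth, $\chi_U>0$ and $F(\chi_U)=\mu$.*
2. *For every $\Phi$ and every $u_0\in\mathcal H$, the flow (1.1) exists for all time, and $\tilde u(t)\to U$ in $L^1(M)$ and in $C^\infty_{\rm loc}(M\setminus Z)$.*

The set $Z$ cannot be omitted, since the equation need not have a smooth solution.

For general data we use a *singular cone condition*:
$$\text{there are } v\in\mathrm{PSH}(\chi)\text{ and }\mu'<\mu\text{ with }P(X_v)\le\mu'\text{ a.e.}\tag{SC}$$

**Theorem 2.** *Let $\chi,\omega,\psi$ be arbitrary, and let $u_0\in\mathcal H$.*

1. *The flow exists for all time, $\min_MF(\chi_u)$ increases to $\mu$, and $F(\chi_u)\to\mu$ in $L^1$.*
2. *If (SC) holds, then all conclusions of Theorem 1 hold.*
3. *The following are equivalent: $\tilde u$ converges in $C^\infty(M)$; the equation $F(\chi_v)=\mathrm{const}$ has a solution in $\mathcal H$; (SC) holds for some $v$ with zero Lelong numbers.*

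**Corollary 3.** *Let $n=2$, with arbitrary $\chi,\omega,\psi$. The flow converges in $C^\infty(M)$ if and only if*
$$2\mu\int_C\chi>b_1\int_C\psi\,\omega$$
*for every irreducible curve $C$ with $C^2<0$. In particular, on a surface without negative curves the equation is always smoothly solvable, and the flow always converges smoothly.*

The last statement covers, for example, $\mathbb P^2$, tori, Hopf surfaces and Inoue surfaces with vanishing second Betti number.

Theorem 1 contains the convergence to a singular solution proved in [Li], and extends it in two directions. It covers all generalized Monge–Ampère equations in the *unstable* Kähler case. It also covers *non-Kähler* data. I do not prove (SC) when $n\ge3$ and (H) fails. I also do not identify the smallest possible $Z$, or give a birational formula for $\mu$ as [Li] does for the $J$-equation.

The main new step is that (H) implies (SC), proved in Section 6. Liu obtains his strict subsolution by mass concentration on Kähler modifications. We use instead a penalized flow for the operator $P$, a comparison inequality with an $L^1$ error term, and the effective strong openness theorem. Sections 3 and 5 adapt the estimates of [Su, Sz, Li] to nonsmooth barriers on Hermitian manifolds.

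## 2. Preliminaries

We use freely that the mean-zero functions in $\mathrm{PSH}(\chi)$ form a compact subset of $L^1$ and are uniformly bounded above.

For integers $p\ge1$ put
$$G_p=-\frac1p\log\Big(\frac1n\sum_iF_i^p\Big),\qquad G_\infty=-\log P .$$
Then
$$G\le G_\infty\le G_p\le G_\infty+\frac{\log n}{p}.\tag{2.1}$$

Let $H$ be $G$ or $G_p$, and write $H=g(\lambda)-\log\psi$. Then $e^{-pg}$, with $p=1$ for $G$, is a symmetric polynomial in the $\lambda_i^{-1}$ with nonnegative coefficients. Its monomials have degrees between $p$ and $np$. Hence $g_i:=\partial g/\partial\lambda_i>0$, $\sum\lambda_ig_i\le n$, and $g$ is a symmetric concave function of $(\log\lambda_i)$. The last property gives
$$(g_{ij})\le-\operatorname{diag}(g_i/\lambda_i),\qquad \frac{g_i-g_j}{\lambda_i-\lambda_j}\le-\frac{g_i}{\lambda_j}.$$
The standard formula for second derivatives of a spectral function now gives, at a diagonal $X$ and for any complex matrix $B$,
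$$D^2H(B,B^*)\le-\sum_{i,j}\frac{g_i}{\lambda_j}|B_{i\bar j}|^2.\tag{2.2}$$

Thus each $H\in\{G,G_p,G_\infty\}$ is concave and increasing in $X$. It tends to $-\infty$ as $X$ tends to a degenerate form. In coordinates it is Lipschitz in the base point, uniformly in $X$. Since $H(\theta X)\ge H(X)+n\log\theta$ for $0<\theta\le1$,
$$H(Y-\varepsilon'\omega)\ge H(Y)+n\log(1-\varepsilon'/\varepsilon)\quad\text{if }Y\ge\varepsilon\omega,\ 0\le\varepsilon'<\varepsilon.\tag{2.3}$$
We also have
$$F-P=\frac{\psi}{\lambda_1}\sum_kc_ke_{k-1}(\lambda_2^{-1},\dots,\lambda_n^{-1}),\qquad (F-P)X^n=\psi\sum_kc_ke_{n-k}(\lambda_2,\dots,\lambda_n)\,\omega^n.\tag{2.4}$$

Write $H[v]\ge a$ if $H(X_v)\ge a$ a.e. Let $\rho_r$ be a standard radial mollifier in a chart. Versions of the next lemma appear in [Ch, Mu, Li].

**Lemma 4.** *Let $H\in\{G,G_p,G_\infty\}$ and $a\in\mathbb R$. Consider $\chi$-psh functions on an open set.*

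(a) *If $H[v]\ge a$, then locally $v$ is the decreasing limit, as $r\downarrow0$, of smooth functions $v^r$ with $\chi_{v^r}\ge\chi_v*\rho_r$ and $H(\chi_{v^r})\ge a-Cr$.*

(b) *If $H[v]\ge a$ and a smooth $\phi$ touches $v$ from above at $z_0$, then $H(\chi_\phi)\ge a$ at $z_0$. If also $\chi_v\ge\varepsilon\omega$, then $\chi_\phi\ge\varepsilon\omega$ at $z_0$.*

(c) *If $H(X_{v_j})\ge a_j$ a.e., where $v_j\to v$ and $a_j\to a$ in $L^1_{\rm loc}$, then $H[v]\ge a$.*

(d) *The condition $H[v]\ge a$ is preserved by finite maxima.*

*Proof.* The singular part of $\chi_v$ is positive. So if $H(X_v)\ge f\in L^1_{\rm loc}$, Jensen's inequality gives
$$H(\chi_v*\rho_r)\ge f*\rho_r-Cr.\tag{2.5}$$
For (a), take $v^r=v*\rho_r+C'r(1+|z|^2)$ with $C'$ large.

For (b), the function $v^r-\phi-\eta|z-z_0|^2$ has local maxima at points tending to $z_0$. At those points $\chi_\phi+\eta\,dd^c|z|^2\ge\chi_{v^r}$. Let $r\to0$ and then $\eta\to0$.

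For (c), apply (2.5) to $v_j$ and let $j\to\infty$. Then use that $\chi_v*\rho_r\to X_v$ a.e.

For (d), take a regularized maximum of the approximants from (a). Its form dominates a convex combination of their forms. Now use concavity and (c). ∎

## 3. The flow

We treat the equation
$$\dot u=\Phi(H(\chi_u))-\beta(u-q)\tag{3.1}$$
in two cases.

* **Case I:** $H=G$ and $\beta=0$. This is (1.1).
* **Case II:** $H=G_p$, $\Phi(y)=y-\text{const}$, $q\in C^\infty(M)$, and $\beta$ is smooth, convex and nondecreasing.

Short-time existence is standard. In a unitary frame diagonalizing $X=\chi_u$, put
$$a_i=\Phi'g_i,\quad L=\sum a_i\partial_i\partial_{\bar i},\quad \mathcal A=\sum a_i,\quad |\partial f|_L^2=\sum a_i|f_i|^2,\quad S=\operatorname{tr}_\omega X.$$
Since $\ddot u=L\dot u-\beta'\dot u$, we have $|\dot u|\le K:=\max|\dot u(0)|$. In Case I, $\max\dot u$ is nonincreasing and $\min\dot u$ is nondecreasing, so $G(\chi_u)$ is uniformly bounded. In both cases $\sum a_i\lambda_i\le\Lambda$ for a constant $\Lambda$, and $\Lambda=n$ in Case II.

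### 3.1 A second-order estimate with a nonsmooth barrier

**Lemma 5.** *Let $u$ solve (3.1) on $[t_0,t_1)$, where $t_1\le\infty$, with $H(\chi_u)$ and $\beta'(u-q)$ bounded. Let $v\in\mathrm{PSH}(\chi)$ and a smooth function $h(t)$ satisfy $y:=u-h-v\ge1$. Suppose there are $\theta,N>0$ such that*
$$\dot u-h'+\sum a_i(Y_{i\bar i}-\lambda_i)\ge\theta(1+\mathcal A)\tag{3.2}$$
*whenever $S\ge N$ and $Y=\chi_\phi$ for a smooth $\phi$ touching $v$ from above at the point in question. Then $S\le Ce^{Cy}$ on $M\times[t_0,t_1)$.*

*Proof.* Since $H$ is bounded below, $S$ is bounded below by a positive constant. Let $\nabla$ be the Chern connection of $\omega$, with torsion $T$. As $\partial X=\partial\chi$, there is a fixed tensor $E$ with
$$\Xi_{ki\bar j}:=\nabla_kX_{i\bar j}+T^l_{ki}X_{l\bar j}=\nabla_iX_{k\bar j}+E_{ki\bar j}.$$
Differentiating this identity and its conjugate, and commuting $\nabla_i$ with $\nabla_{\bar k}$, gives
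$$\nabla_{\bar k}\nabla_kX_{i\bar i}=\nabla_i\nabla_{\bar i}X_{k\bar k}-2\operatorname{Re}\sum_j\overline{T^j_{ki}}\,\nabla_kX_{i\bar j}+O(S).$$
Apply $\operatorname{tr}_\omega dd^c$ to (3.1). Use (2.2), $\Phi''\le0$ and $\beta',\beta''\ge0$, and complete the square:
$$(\partial_t-L)S\le-\sum_{i,j,k}\frac{a_i}{\lambda_j}|\Xi_{ki\bar j}|^2+CS(1+\mathcal A).$$
By Cauchy–Schwarz,
$$\sum_k\frac{|\Xi_{ki\bar k}|^2}{\lambda_k}\ge\frac1S\Big|\sum_k\Xi_{ki\bar k}\Big|^2\ge\frac{|\partial_iS|^2-C|\partial_iS|}{S}.$$
Therefore
$$(\partial_t-L)\log S\le C_0(1+\mathcal A)+\frac{C_0}{S}\sqrt{\mathcal A}\,|\partial\log S|_L.\tag{3.3}$$

Put $A=(C_0+1)/\theta$. Following an idea of Phong–Sturm, also used in [Su], consider $\log S-Ay-\log y$. This function is upper semicontinuous, so it attains a maximum $Q_0$ on $M\times[t_0,t']$ for each $t'<t_1$. It suffices to bound $Q_0$ independently of $t'$. We may assume that $t>t_0$ and $S\ge N$ at the maximum point.

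Define a smooth function $\hat y>0$ by $A\hat y+\log\hat y=\log S-Q_0$. Then $\hat y\le y$, with equality at the maximum point. So $\phi=u-h-\hat y$ touches $v$ from above there, and $\dot\phi\le0$. By (3.2), $(\partial_t-L)\hat y\ge\theta(1+\mathcal A)$ at this point. Hence
$$(\partial_t-L)\log S\ge A\theta(1+\mathcal A)+y^{-2}|\partial\hat y|_L^2,\qquad|\partial\log S|_L\le(A+1)|\partial\hat y|_L .$$
Combining this with (3.3) gives
$$1+\mathcal A\le\frac{C_0^2(A+1)^2y^2}{4S^2}\,\mathcal A.$$
Thus $S\le Cy$ at the maximum point, and $Q_0\le C$. ∎

**Higher regularity.** Suppose $S$, $H(\chi_u)$ and $u$ are bounded on a parabolic cylinder. In Case I we may first subtract a constant from $u$. Then $\chi_u$ is uniformly equivalent to $\omega$, and $\dot u$ is Hölder continuous by the Krylov–Safonov theorem. The complex Evans–Krylov estimate [TWWY] gives $C^{2,\alpha}$ bounds on time slices. Interpolation in time and Schauder theory then bound all derivatives on smaller cylinders.

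**Long-time existence.** On a finite time interval, $u$, $H(\chi_u)$ and $\beta'(u-q)$ are bounded. Take $v=0$ and $h=-(K+\Lambda+1)t-C$ in Lemma 5. Then $Y\ge\chi$, so (3.2) holds. Hence $S$ is bounded and the flow extends. So (3.1) has a solution for all time in both cases.

### 3.2 Semiconcavity in time

For the $J$-flow, an inequality of the following type is used in [Li].

**Lemma 6.** *With $C_1=4\Lambda+2K$ we have $\ddot u\le C_1/t$. Consequently, for $0<s<t$ and $\eta>0$,*
$$\frac{u(t+\eta t)-u(t)}{\eta t}-C_1\eta\ \le\ \dot u(t)\ \le\ \frac{u(t)-u(t-s)}{s}+\frac{C_1s}{t-s}.\tag{3.4}$$

*Proof.* Let $Q=\ddot u$, so that $L\dot u=Q+\beta'\dot u$. Differentiate (3.1) twice in $t$. By (2.2) and Cauchy–Schwarz,
$$(\partial_t-L)Q\le-\sum_i\frac{a_i}{\lambda_i}\dot u_{i\bar i}^2-\beta'Q\le-\frac{(Q+\beta'\dot u)^2}{\Lambda}-\beta'Q.$$
Suppose $Q>0$. If $\beta'K\le Q/2$, the right side is at most $-Q^2/(4\Lambda)$. Otherwise it is at most $-Q^2/(2K)$. The maximum principle applied to $tQ$ gives $tQ\le C_1$. Taylor's formula gives (3.4). ∎

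### 3.3 Proof of Theorem 2(1)

Consider Case I, and let $\ell=\lim_{t\to\infty}\max\dot u$. By the comparison principle,
$$u(t)-u(t-s)\le\max(u(s)-u_0)\le m(s)+C.$$
Letting $t\to\infty$ in the upper bound of (3.4) gives $s\ell\le m(s)+C$. Since also $m'\le\max\dot u$, we get $m(t)=\ell t+o(t)$.

Averaging the lower bound of (3.4) over $M$ gives $\liminf m'\ge\ell-C_1\eta$ for every $\eta>0$. So $m'\to\ell$, and therefore $\dot u\to\ell$ in $L^1$. With $b'=\Phi^{-1}(\ell)$ this means
$$\max G(\chi_u)\downarrow b',\qquad G(\chi_u)\to b'\ \text{ in }L^1.$$

By definition $b=\inf_{v\in\mathcal H}\max G(\chi_v)$, so $b\le b'$. By Lemma 4(c), every $L^1$ limit point $U$ of $\tilde u(t)$ as $t\to\infty$ satisfies $G[U]\ge b'$. For $v\in\mathcal H$, Lemma 4(b) at a maximum of $U-v$ gives $\max G(\chi_v)\ge b'$. Hence $b=b'$. ∎

We record that
$$\text{every limit point }U\text{ of }\tilde u(t)\text{ satisfies }G[U]\ge b.\tag{3.5}$$

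## 4. A barrier that is continuous off an analytic set

We combine Kiselman's attenuation of singularities with gluing by maxima, in the manner of Demailly and Błocki–Kołodziej. The point is that this preserves the cone condition.

Take finitely many coordinate balls $B_j'\Subset B_j$, with charts defined near $\overline{B_j}$, such that the $B_j'$ cover $M$. Choose smooth functions $\vartheta_j$ equal to $0$ on $B'_j$ and to $-2$ near $\partial B_j$. Suppose functions $f_j$ on $B_j$ satisfy $|f_i-f_j|\le d$ on overlaps. Then in
$$\max_{j:\,z\in B_j}(f_j+d\,\vartheta_j)(z)\tag{4.1}$$
the $j$-th term is irrelevant near $\partial B_j$. So (4.1) is locally a finite maximum of functions defined on a common open set.

**Lemma 7.** *Suppose $v$ satisfies (SC). Then there are $\varepsilon_0,\delta>0$, a proper analytic set $Z$, and a function $\underline v\in\mathrm{PSH}(\chi)$, finite and continuous on $M\setminus Z$, such that*
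$$\underline v\le0,\qquad\chi_{\underline v}\ge\varepsilon_0\omega,\qquad G_\infty[\underline v]\ge b+4\delta.$$
*If $v$ has zero Lelong numbers, then $Z=\emptyset$.*

*Proof.* Replace $v$ by $(1-\eta)v$ with $\eta$ small. We may then assume $\chi_v\ge2\varepsilon_0\omega$ and $G_\infty[v]\ge b+5\delta$. For small $c>0$, define on $B_j$
$$\Psi_j(z,r)=v*\rho_r(z)+c^{-2}r^2-c\log r,\qquad v_j(z)=\inf_{0<r\le c}\Psi_j(z,r).$$
Constants $C$ below are independent of $c$. Let $\nu(z)=\lim_{r\to0}v*\rho_r(z)/\log r$ be the Lelong number. By Siu's theorem, $Z=\{\nu\ge c\}$ is a proper analytic set.

*Smoothness.* The function $v*\rho_r+Cr^2$ is nondecreasing and convex in $\log r$. So $\Psi_j$ has positive second derivative in $\log r$. Its slope is positive at $r=c$, and tends to $\nu(z)-c$ as $r\to0$. For $z\notin Z$ the infimum is therefore attained at a unique nondegenerate interior point. Hence $v_j$ is smooth off $Z$.

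*The cone condition.* Write $r=|\zeta|$ with $\zeta\in\mathbb C^*$, so that $v*\rho_r(z)=\int v(z+\zeta x)\rho_1(x)\,dx$. Write $X[\xi]$ for the value of a Hermitian form on a vector $\xi$. Implicit differentiation at the minimizer gives
$$dd^cv_j[\xi]=\min_{\tau\in\mathbb C}dd^c_{z,\zeta}\Psi_j[(\xi,\tau)].$$
We have $dd^cv\ge X_v-\chi$. For $|x|\le1$ we also have
$$\chi(z)[\xi]-\chi(z+\zeta x)[\xi+\tau x]\ge-Cc|\xi|^2-\tfrac12c^{-2}|\tau|^2.$$
It follows that
$$\chi_{v_j}[\xi]\ge\inf_\tau\int\Big(X_v(z+\zeta x)[\xi+\tau x]+\tfrac12c^{-2}|\tau x|^2\Big)\rho_1(x)\,dx-Cc|\xi|^2.$$
For a positive matrix $X$,
$$\min_{\xi'}\big(X[\xi+\xi']+\tfrac12c^{-2}|\xi'|^2\big)=X'[\xi],\qquad X':=(X^{-1}+2c^2I)^{-1}.$$
Hence $\chi_{v_j}\ge X_v'*\rho_r-Cc\,\omega$ at $z$, where $r$ is the minimizer.

The matrices $X_v^{-1}$ are uniformly bounded, and $P$ is a Lipschitz function of $X^{-1}$ on bounded sets. So $P(X_v')\le P(X_v)+Cc^2$ and $X'_v\ge(2\varepsilon_0-Cc^2)\omega$. Jensen's inequality and (2.3) now give, on $B_j\setminus Z$,
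$$\chi_{v_j}\ge(2\varepsilon_0-Cc)\omega,\qquad G_\infty(\chi_{v_j})\ge b+5\delta-Cc.\tag{4.2}$$

*Overlaps.* A psh function $\varphi$ has locally bounded mean oscillation. Indeed, $s(r)=\max_{\overline B(z,r)}\varphi$ is convex in $\log r$, so $s(3r)-s(r)\le C$ for small $r$. Apply the sub-mean inequality on the ball of radius $2r$ about a point where $s(r)$ is attained. It bounds the mean of $s(3r)-\varphi$ over $B(z,r)$ by $4^nC$.

It follows that $|\nabla(v*\rho_r)|\le C/r$. Also $v\le v*\rho_r+Cr^2$. A ball of radius $cr$ in the $i$-th chart lies in the concentric ball of radius $Ccr$ in the $j$-th chart. Therefore
$$\Psi_i(z,cr)\le\Psi_j(z,r)+d,\qquad d:=Cc+c\log(1/c).$$
Thus $|v_i-v_j|\le d$ on overlaps, off $Z$.

Define $\underline v$ on $M\setminus Z$ by (4.1) with $f_j=v_j$. Since $d\to0$ as $c\to0$, the required bounds follow for small $c$ from (4.2), (2.3) and Lemma 4(d). The function $\underline v$ is bounded above, so it extends across $Z$ with $\chi_{\underline v}\ge\varepsilon_0\omega$. Finally, subtract a constant. ∎

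## 5. Proof of Theorem 2(2) and (3)

Assume (SC), and take $\underline v,Z,\varepsilon_0,\delta$ from Lemma 7. They do not depend on $\Phi$ or $u_0$. By (2.3) and the first identity in (2.4), there are $\varepsilon\in(0,\varepsilon_0/4)$ and $R>0$ such that
$$Y\ge\tfrac{\varepsilon_0}2\omega,\quad G_\infty(Y)\ge b+3\delta,\quad X\ge Y-\varepsilon\omega,\quad\lambda_1(X)\ge R\quad\Longrightarrow\quad G(X)\ge b+2\delta.\tag{5.1}$$
Choose $t_0$ such that $G(\chi_u)\le b+\delta$ for $t\ge t_0$.

**Step 1: $\tilde u\ge\underline v-C$ for $t\ge t_0$.** We use the Alexandrov–Bakelman–Pucci argument of Błocki and Székelyhidi [Sz].

Fix $t$, and let $I=\min(\tilde u-\underline v)$ be attained at $z_0$. On a coordinate ball $B$ of fixed radius $r_0$ about $z_0$, put
$$f=\tilde u-\underline v^{\,r}+\varepsilon'|z-z_0|^2.$$
Here $\underline v^{\,r}$ comes from Lemma 4(a), and $\varepsilon'>0$ is fixed with $\varepsilon'dd^c|z|^2\le\varepsilon\omega$. Then $f(z_0)\le I$. For small $r$ we also have $f\ge I+\varepsilon'r_0^2/2$ on $\partial B$.

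Let $\Gamma\subset B$ be the set where $f$ has a supporting affine function of slope less than $\varepsilon'r_0/2$. Every such slope occurs, so $\int_\Gamma\det D^2f\ge1/C$. On $\Gamma$ we have $D^2f\ge0$ and $f\le I+C$.

In particular $\chi_u\ge\chi_{\underline v^r}-\varepsilon\omega$ on $\Gamma$, so (5.1) forces $\chi_u\le R\omega$ there. As $\chi_{\underline v^r}>0$, the trace of $D^2f$ is bounded on $\Gamma$, and hence so is its determinant. Thus $\Gamma$ has volume at least $1/C$. On $\Gamma$ we have $\tilde u\le I+C$. Since $\|\tilde u\|_{L^1}\le C$, we conclude that $I\ge-C$.

**Step 2: estimates off $Z$.** We apply Lemma 5 with $v=\underline v$ and $h=m-C$. Let $Y$ be as in that lemma. By Lemma 4(b) and (5.1), the form $Y-\varepsilon\omega+R\,i\,dz_1\wedge d\bar z_1$ satisfies $G\ge b+2\delta$. Now $\Phi\circ G$ is concave and $m'\le\Phi(b+\delta)$. Hence
$$\dot u-m'+\sum a_i(Y_{i\bar i}-\lambda_i)\ge\Phi(b+2\delta)-\Phi(b+\delta)+\varepsilon\mathcal A-Ra_1.$$
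Since $a_1\le\Lambda/\lambda_1$, (3.2) holds when $S$ is large. Therefore
$$S\le Ce^{-C\underline v}\qquad(t\ge t_0).$$
By higher regularity, $\tilde u(t)$ is bounded in $C^\infty_{\rm loc}(M\setminus Z)$. So every sequence of times tending to infinity has a subsequence $t_j$ along which $\tilde u$ converges in $L^1(M)$ and in $C^\infty_{\rm loc}(M\setminus Z)$. By Theorem 2(1), the limit $U$ satisfies $G(\chi_U)=b$ on $M\setminus Z$.

**Step 3: a strict subsolution near $Z$.** Take a cover as in Section 4, fine enough that near each $\overline{B_j}$ there is a holomorphic $f_j\not\equiv0$ vanishing on $Z$, with $|f_j|\le1$. By the Łojasiewicz gradient inequality, $|\partial f_j|\ge C^{-1}|f_j|^{1-2\alpha}$ near $Z\cap\overline{B_j}$ for some small $\alpha>0$. There the trace of $dd^c|f_j|^{2\alpha}$ is at least $C^{-1}|f_j|^{-2\alpha}$ a.e., which tends to infinity at $Z$.

Choose $\varepsilon''>0$ with $\varepsilon''dd^c\vartheta_j\ge-\varepsilon\omega$, and put
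$$v_*=\underline v+\varepsilon''\max_{j:\,z\in B_j}\big(|f_j|^{2\alpha}+\vartheta_j\big).$$
Then $v_*$ is $\chi$-psh and continuous off $Z$. By (5.1) and Lemma 4(d), $G[v_*]\ge b+2\delta$ on an open neighbourhood $\Omega\ne M$ of $Z$. If $Z=\emptyset$, take $\Omega=\emptyset$.

**Step 4: uniqueness.** Let $U=\lim\tilde u(t_j)$ be as in Step 2. Let $V\in\mathrm{PSH}(\chi)$ satisfy $G[V]\ge b$. For $0<\eta<1$, the function $V_\eta=(1-\eta)V+\eta v_*$ satisfies $G[V_\eta]\ge b+2\eta\delta$ on $\Omega$.

For large $j$ we have $G(\chi_{u(t_j)})<b+2\eta\delta$ on $M$. By Lemma 4(b), $V_\eta-\tilde u(t_j)$ then attains its maximum on the compact set $M\setminus\Omega$. Letting $j\to\infty$ and then $\eta\to0$ gives
$$V-U\le\max_{M\setminus\Omega}(V-U)\quad\text{on }M\setminus Z.$$
So $V-U$ attains its maximum on the connected manifold $M\setminus Z$.

By Lemma 4(b) and concavity, $V-U$ is a viscosity subsolution there of the linear elliptic equation $DG(\chi_U)(dd^c\,\cdot)=0$. By the strong maximum principle it is constant. If $V$ has mean zero, then $V=U$.

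By (3.5), all limit points of all the flows (1.1) equal $U$. This proves part (2).

**Part (3).** A smooth limit of $\tilde u$ solves $F=\mu$, by part (1).

Suppose $F(\chi_v)=a$ with $v\in\mathcal H$. Then $a\le\mu$ by definition. For any $v'\in\mathcal H$, evaluating at a maximum of $v-v'$ gives $\min F(\chi_{v'})\le a$. So $a=\mu$, and $v$ satisfies (SC) because $P<F$.

Finally, if (SC) holds with zero Lelong numbers, then $Z=\emptyset$, and part (2) gives smooth convergence. ∎

## 6. Proof of Theorem 1

By Theorem 2, it suffices to show that (H) implies (SC). **Assume that (H) holds and (SC) fails.** By (3.5), we can fix $U\in\mathrm{PSH}(\chi)$ with $U\le0$ and $G[U]\ge b$.

We will construct $\chi$-psh functions $W\le U$, arbitrarily close to $U$ in $L^1$, such that $e^{A(U-W)}$ is not integrable for one fixed $A$. This will contradict strong openness.

### 6.1 A penalized flow for $P$

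**Lemma 8.** *Let $\sigma,\varepsilon>0$, and let $q\ge U$ be smooth. There is $w\in\mathcal H$ with*
$$w\le q+\varepsilon,\qquad\int_M(U-w)=\sigma,\qquad|P(\chi_w)-\mu|<\varepsilon\ \text{ on }\{w\le U\}.$$

*Proof.* By (2.1), there is $C_q>0$, independent of $p$, such that $G_p(X)-b\le C_q$ whenever $0<X\le\chi_q$ at a point. Fix a smooth convex function $\beta$ that vanishes on $(-\infty,0]$ and has $\beta(\varepsilon)\ge C_q+1$. Put $\tau=(2\log n)/p$. By Section 3 we can solve, for all time,
$$\dot w=G_p(\chi_w)-b-\tau-\beta(w-q),\qquad w(0)=0.$$
The constants $K$ and $C_1$ of Section 3 are bounded independently of $p$.

*Upper bound.* At a spatial maximum of $w-q$ where $w-q\ge\varepsilon$, we have $\dot w\le-1$. Hence
$$w\le q+\max(\varepsilon,\|q\|_\infty-t).\tag{6.1}$$

*Lower bound.* We claim that
$$w\ge U-\tau t.\tag{6.2}$$
Otherwise, for some $\tau'>\tau$ and some $t'$, the function $U-w-\tau't$ has a positive maximum on $M\times[0,t']$. This maximum occurs at a positive time, so $\dot w\le-\tau'$ there. At that point $w<U\le q$, so $\beta(w-q)=0$. Also $G_p(\chi_w)\ge G(\chi_w)\ge b$ by Lemma 4(b). Thus $\dot w\ge-\tau$, a contradiction.

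*Choice of time.* Suppose $\int(U-w(t))<\sigma$ for all $t$. By (6.1), $w(t)$ is then bounded in $L^1$. By concavity and $\beta\ge0$, the averages $\bar w_t=\frac1t\int_0^tw(s)\,ds$ satisfy
$$G_p(\chi_{\bar w_t})\ge b+\tau+w(t)/t.$$
By Lemma 4(c), a limit point $v$ of $\bar w_t$ satisfies $G_p[v]\ge b+\tau$. By (2.1), $G_\infty[v]\ge b+\tau/2$. This is (SC), which we assumed false.

Since $\int(U-w(0))\le0$, there is therefore a time $t_p$ with $\int(U-w(t_p))=\sigma$. By (6.2), $\sigma\le\tau t_p\int_M\omega^n$. Hence $t_p\to\infty$ as $p\to\infty$. In particular $w(t_p)\le q+\varepsilon$ for large $p$.

*The velocity at time $t_p$.* The comparison principle and (6.1) give
$$w(t)-w(t-s)\le\max_M w(s)_+\le C,$$
with $C$ independent of $p$. The upper bound in (3.4), with $s=\sqrt{t_p}$, gives $\dot w(t_p)\le o(1)$ uniformly on $M$.

At a point where $w(t_p)\le U$, (6.2) gives $w(t_p+\eta t_p)-w(t_p)\ge-\tau(1+\eta)t_p$. The lower bound in (3.4), with $\eta=\sqrt\tau$, gives $\dot w(t_p)\ge-C\sqrt\tau$. The penalty term vanishes at such a point.

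So $G_p(\chi_{w(t_p)})\to b$ uniformly on $\{w(t_p)\le U\}$. By (2.1), $w(t_p)$ has the required properties for large $p$. ∎

### 6.2 A comparison inequality

This is the only place where (H) is used. Write $|D|=\int_D\omega^n$.

**Lemma 9.** *There is $A>0$, independent of $\sigma,\varepsilon,q$, with the following property. If $w$ is as in Lemma 8 and $\varepsilon\le1$, then for all but countably many $s>0$,*
$$\big|\{U-w>s\}\big|\le A\varepsilon+A\int_M(U-w-s)_+ .$$

*Proof.* Put $a=\mu+\varepsilon$. For a locally bounded $\chi$-psh function $\phi$, define the signed measure
$$\mathcal M(\phi)=a\chi_\phi^n-\psi\sum_kb_k\chi_\phi^{n-k}\wedge\omega^k$$
by expanding in Bedford–Taylor products. For smooth $\phi$ with $\chi_\phi>0$, it equals $(a-F(\chi_\phi))\chi_\phi^n$. By [BT], these products are weakly continuous along decreasing sequences, and $\mathcal M(\max(\phi,\phi'))=\mathcal M(\phi)$ on $\{\phi>\phi'\}$.

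*Total masses.* By (H), the coefficient of $(dd^c\phi)^i$ in $\mathcal M(\phi)$ is $dd^c$-closed for $i\ge2$. These terms integrate to zero over $M$. The term with $i=1$ integrates to $\int\phi\,dd^c\Theta$, where $\Theta$ is a smooth form with bounds independent of $\varepsilon\le1$. The same reasoning applies to $\chi_w^n$, where we may normalize $w$ to have mean zero. Hence, for bounded $\phi\in\mathrm{PSH}(\chi)$,
$$\int_M\big(\mathcal M(\phi)-\mathcal M(w)\big)\le C\|\phi-w\|_{L^1},\qquad\int_M\chi_w^n\le C.\tag{6.3}$$

*Two positivity facts.* Let $\phi$ be locally bounded and $\chi$-psh on an open set.

(i) If $F(X_\phi)\le a$ a.e., then $\mathcal M(\phi)\ge0$. This follows from Lemma 4(a) by passing to the limit.

(ii) If $P(X_\phi)\le a$ a.e., then $\mathcal M(\phi)\ge0$ on every Borel set of Lebesgue measure zero. Indeed, by (2.4), for every $\eta>0$,
$$(F-P)X^n\le\frac{C\,(X+\omega)^n}{1+\lambda_1}\le\eta(X+\omega)^n+C_\eta\omega^n.$$
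Lemma 4(a) then gives $\mathcal M(\phi)\ge-\eta(\chi_\phi+\omega)^n-C_\eta\omega^n$. Restrict to the null set and let $\eta\to0$.

*Comparison.* Choose $s>0$ such that $D_0=\{U-w=s\}$ has measure zero. Put $D=\{U-w>s\}$ and $\phi=\max(w,U-s)$. We compare $\mathcal M(\phi)$ and $\mathcal M(w)$ on three sets.

* The open set $\{P(\chi_w)<a\}$ contains $D_0$. On it $P(X_\phi)\le a$ a.e., by Lemma 4(d). So $\mathcal M(\phi)\ge0$ on $D_0$, by (ii).
* Locally choose a smooth $\phi_0<w$ with $F(\chi_{\phi_0})\le\mu$, for example a large multiple of $|z|^2$ minus a constant. Then $U'=\max(U-s,\phi_0)$ is locally bounded, $\phi=\max(U',w)$ and $D=\{U'>w\}$. So $\mathcal M(\phi)=\mathcal M(U')\ge0$ on $D$, by Lemma 4(d) and (i).
* On the open set $M\setminus(D\cup D_0)$ we have $\phi=w$.

Together with (6.3), this gives
$$-\int_D\mathcal M(w)\le C\int_M(U-w-s)_+.\tag{6.4}$$

Choose $k\le n-1$ with $c_k>0$. On $D$ we have $P(\chi_w)\le\mu+1$, so $e_k(\lambda_2^{-1},\dots,\lambda_n^{-1})$ is bounded above. The arithmetic–geometric mean inequality then gives a positive lower bound for $\lambda_2\cdots\lambda_n$, and hence for $e_{n-k}(\lambda_2,\dots,\lambda_n)$. By (2.4), there is a uniform $\kappa>0$ such that, on $D$,
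$$-\mathcal M(w)=(F-P)\chi_w^n-(a-P)\chi_w^n\ge\kappa\,\omega^n-2\varepsilon\chi_w^n.$$
Insert this in (6.4) and use (6.3). ∎

### 6.3 The contradiction

Fix $\sigma>0$. Apply Lemma 8 with smooth $q_j\downarrow U$ and $\varepsilon_j\to0$. The resulting functions $w_j$ all have the same mean. So a subsequence converges in $L^1$ and a.e. to some $W_\sigma\in\mathrm{PSH}(\chi)$, with
$$W_\sigma\le U,\qquad\|U-W_\sigma\|_{L^1}=\sigma.$$
Let $I(s)=\int(U-W_\sigma-s)_+$. This function is Lipschitz, and $I(0)=\sigma$. Lemma 9 and Fatou's lemma give
$$-I'(s)=\big|\{U-W_\sigma>s\}\big|\le A\,I(s)\quad\text{for a.e. }s>0.$$
Hence $I(s)\ge\sigma e^{-As}$, and
$$\int_Me^{A(U-W_\sigma)}\ge A^2\int_0^\infty e^{As}I(s)\,ds=\infty\qquad\text{for every }\sigma>0.\tag{6.5}$$

We now use two published results. Let $B'\Subset B$ be balls in $\mathbb C^n$, and let $\varphi$ be psh near $\overline B$.

* **Demailly** ([De, §3]; see also [DK, §4]). There are finitely many holomorphic functions $f_l$ on $B$ with $\int_B|f_l|^2e^{-\varphi}<\infty$ and $e^\varphi\le C\sum_l|f_l|^2$ on $B'$. This is the Ohsawa–Takegoshi lower bound for the Bergman kernel, combined with the strong Noetherian property.
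* **Hiep** ([Hi, Main theorem (ii)], an effective form of the strong openness theorem of Guan–Zhou). Let $f$ be holomorphic with $\int_B|f|^2e^{-\varphi}<\infty$. If psh functions $\varphi_j\le\varphi$ converge to $\varphi$ in $L^1(B)$, then $|f|^2e^{-\varphi_j}\to|f|^2e^{-\varphi}$ in $L^1(B')$.

Apply these in a chart to $\varphi=A(U+C|z|^2)$ and $\varphi_j=A(W_{1/j}+C|z|^2)$. They show that
$$e^{A(U-W_{1/j})}\le C\sum_l|f_l|^2e^{-\varphi_j}$$
is integrable on $B'$ for large $j$. Finitely many such balls cover $M$, which contradicts (6.5).

So (SC) holds, and Theorem 1 is proved. ∎

## 7. Proof of Corollary 3

For $n=2$ we have $P(X)=b_1\psi/(2\lambda_2)$. Put $\gamma=\chi-\frac{b_1\psi}{2\mu}\omega$. Then $v\in\mathcal H$ and $P(\chi_v)<\mu$ hold exactly when $v$ is smooth and $\gamma+dd^cv>0$. By Theorem 2(3) and its proof, the flow converges smoothly if and only if such a $v$ exists. In that case $\int_C\gamma>0$ for every curve $C$.

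Conversely, assume $\int_C\gamma>0$ for every irreducible curve with $C^2<0$. Condition (H) is vacuous, so (SC) holds by Section 6. This gives a quasi-psh $v$ with $\gamma+dd^cv\ge2\delta\omega$ for some $\delta>0$. By Demailly's regularization theorem [De, Proposition 3.7], we may replace $v$ by a function with analytic singularities satisfying $\gamma+dd^cv\ge\delta\omega$. It is smooth off a proper analytic set $Z'$ and tends to $-\infty$ along $Z'$.

*Curves with $C^2\ge0$.* Let $s_C$ be the canonical section of $\mathcal O(C)$, with a Hermitian metric of curvature form $\Theta_C$. Choose $\nu\ge0$ such that $v'=v-\nu\log|s_C|^2$ is quasi-psh and not identically $-\infty$ on $C$. Then $\gamma-\nu\Theta_C+dd^cv'\ge\delta\omega$. Integrating over the normalization of $C$ gives
$$\int_C\gamma\ge2\pi\nu\,C^2+\delta\int_C\omega>0.$$
So $\int_C\gamma>0$ for every irreducible curve.

*Gluing.* The rest is the usual argument, as in the work of Demailly–Păun. Let $\Sigma$ be the finite set of singular and isolated points of $Z'$. Choose a smooth $\phi_0$ near $\Sigma$ with $\gamma+dd^c\phi_0>0$.

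On the normalization of each curve in $Z'$, solve a Poisson equation with small point masses over $\Sigma$. Since $\int_C\gamma>0$, this gives a smooth function $f$ on $Z'\setminus\Sigma$ with $\gamma|_{Z'}+dd^cf>0$ and $f\to-\infty$ at $\Sigma$.

Away from a small neighbourhood of $\Sigma$, extend $f$ off $Z'$ and add a large multiple of the squared distance to $Z'$. This makes $\gamma+dd^cf$ positive in all directions near that part of $Z'$. A regularized maximum with $\phi_0-C'$, for $C'$ large, gives a smooth $\phi_1$ near all of $Z'$ with $\gamma+dd^c\phi_1>0$.

Finally, for large $C''$, a regularized maximum of $\phi_1-C''$ and $v$ is a smooth function $\phi$ on $M$ with $\gamma+dd^c\phi>0$. ∎
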